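\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Isomorphism Theorems for Gaussian Automorphisms\\ via Unitary Dual Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ergodic Gaussian automorphisms up to isomorphism. Firstly, for singular spectral measures, a complete invariant is given by the maximal spectral type together with the integrals of the multiplicity function against the measures preserved by the nonsingular translations of that type. When these data agree, an isomorphism is obtained from two actions of unitary matrices with random entries, modelled on the action of the unitary dual group in free probability. Secondly, we determine exactly when such an automorphism remembers its spectral measure and its multiplicity. This fails in general, but it holds in the mixing case, where every isomorphism turns out to be linear. Thirdly, in combination with Ornstein's theorem, we obtain the classification for arbitrary continuous spectral measures.
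\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} 37A35; 37A50, 60G15, 43A05, 46L10.

\section{Introduction}

This article solves the isomorphism problem for ergodic Gaussian automorphisms, that is, for the shifts of ergodic stationary Gaussian processes. The device that produces our isomorphisms is taken from the de Finetti theorems for the unitary dual group of Baraquin, C\'ebron, Franz, Maa{\ss}en and Weber~\cite{BCFMW}.

The law of a centered stationary Gaussian sequence is determined by its spectral measure $\mu$ on the circle. Equivalent measures give isomorphic shifts, since one process is then a linear filter of the other. An isomorphism, however, may be any invertible stationary coding, and it need not be linear. The problem is to decide how much of $\mu$ survives such codings. For general ergodic transformations, isomorphism is not even a Borel relation~\cite{FRW}. For Gaussian ones we will find an explicit answer.

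\subsection{Overview of known results on Gaussian automorphisms}

Write $T_\mu$ for the shift with continuous spectral measure $\mu$. The results closest to ours are the following.
\begin{center}\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
Assumption & Conclusion & Ref.\\
\hline\hline
$\mu$ absolutely continuous & $T_\mu$ is Bernoulli of infinite entropy & \cite{Ornstein,Pinsker,delaRue}\\
\hline
$\mu$ singular & $T_\mu$ has zero entropy & \cite{Pinsker,delaRue}\\
\hline\hline
$\mu\perp\mu^{*k}$ for all $k\ge2$ & the Gaussian space is a spectral subspace & \cite{CFS}\\
\hline
$\mu$ symmetrized Kronecker & ergodic processes with spectrum $\mu$ are Gaussian & \cite{FS}\\
 & factors and centralizer are known & \cite{Thouvenot}\\
\hline
all ergodic self-joinings Gaussian & factors, centralizer and disjointness are known & \cite{LPT}
\end{tabular}
\end{center}

The first line describes complete flexibility: all absolutely continuous measures give the same system. The last three assumptions lead to rigidity. The theory of Lema\'nczyk, Parreau and Thouvenot~\cite{LPT} covers in particular all Gaussian automorphisms with simple spectrum. These assumptions leave a large gap, which contains for instance the singular measures with $\mu*\mu\ll\mu$. As far as we know, no classification was available for general singular measures, not even for the mixing ones. We will see that both flexibility and rigidity occur in this gap.

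\subsection{The role of translations in the proofs: dominant letters}

In the chaos decomposition, a random variable is a superposition of words $(x_1,\dots,x_n)$ of frequencies, and such a word oscillates with frequency $x_1+\dots+x_n$. We call a letter dominant if adding all the other letters to it is a nonsingular translation of the maximal spectral type. Our main obstruction says that almost every word of a stationary \emph{Gaussian} process has a dominant letter. Otherwise, at fine spectral resolution, many independent Gaussian variables would be correlated with polynomials in far fewer Gaussian variables, and an information inequality forbids this.

For singular measures, the dominant letter is unique. An isomorphism is thus linear in the dominant letters, with coefficients depending on the other letters. This brings us to matrices with random entries.

\subsection{The kind of action: unitaries with random entries}

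In~\cite{BCFMW}, a unitary matrix acts by $x_i\mapsto\sum_ju_{ij}x_j$, where the $u_{ij}$ are themselves random variables, free from the $x_j$ and living in one probability space with them. The coefficients are then integrated out by a conditional expectation. Circular families are invariant under this dual group action, and invariant infinite sequences are operator-valued circular \cite[Example~4.3 and Theorem~5.7]{BCFMW}.

We use the commutative form of this action, with independence in place of freeness and with infinite matrices. The invariance of Gaussian families is classical there, see \cite{Freedman,UZ}. What we take from~\cite{BCFMW} is to keep the coefficients inside the system, so that the action becomes a change of generators. One part of a Gaussian process supplies the entries of a stationary unitary matrix, and this matrix rotates the other part. Integrating out the coefficients gives the traces which decide whether such a matrix exists.

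\subsection{Further reading}

Nonsingular translations of singular measures are studied systematically by Host, M\'ela and Parreau~\cite{HMP}. Our Lemma~\ref{lem-weil} and the Fourier argument in Corollary~\ref{cor-mixing} belong to that circle of ideas, and we claim no novelty for them. For ideals in measure algebras, see Taylor~\cite{Taylor}. Comparing cocycles by means of projections in a fixed point algebra is the method of Connes and Takesaki~\cite{CT}. In free probability, Gaussian constructions over a coefficient algebra appear in \cite{Shlyakhtenko,KW}, and the class of the convolution powers of $\mu$ serves as an invariant of free Araki--Woods factors in~\cite{HSV}.

\section{Main results}\label{sec-main}

Our theorems answer the following question.
\begin{quote}
\emph{Which part of the spectral data of a stationary Gaussian process is determined by its shift?}
\end{quote}

Let $\T=\mathbb R/\mathbb Z$, with Lebesgue measure $\lambda$. An ergodic Gaussian automorphism $T_{\mu,m}$ is given by a continuous symmetric probability measure $\mu$ on $\T$ and a symmetric multiplicity function $m$ with values in $\{1,2,\dots,\infty\}$. A single process corresponds to $m=1$. The maximal spectral type of $T_{\mu,m}$ is
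\begin{equation}\label{eq-sigma}
\sigma=\sigma_\mu=\sum_{k\ge0}2^{-k-1}\mu^{*k},\qquad \mu^{*0}=\delta_0 .
\end{equation}
We regard $m$ as defined $\sigma$-almost everywhere, with $m=0$ where $d\mu/d\sigma=0$.

For $g\in\T$, let $A_g$ be the set on which $\sigma$ is absolutely continuous with respect to $\sigma*\delta_{-g}$. This is the largest set on which translation by $g$ is nonsingular. A measure $\tau=f\sigma$, with $f\colon\T\to[0,\infty]$ Borel, is called \emph{invariant} if translation by $g$ carries $\tau|_{A_g}$ to $\tau|_{A_{-g}}$ for $\sigma$-almost every $g$. The \emph{rigid set} is
\[
R=\{x\in\T\mid x\notin A_g\text{ for $\sigma$-almost every }g\ne0\}.
\]
These notions depend only on the class of $\sigma$.

\subsection{Classification for singular spectral measures}

Firstly, we treat the zero entropy case. Only $\mu$ and $\nu$ are assumed to be singular, and their convolution powers need not be.

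\begin{thm*}[classification in the singular case, Theorem~\ref{thm-singular}]
Let $\mu$ and $\nu$ be singular. The following are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$1.$] The automorphisms $T_{\mu,m}$ and $T_{\nu,n}$ are isomorphic.
\item[$2.$] We have $\sigma_\mu\sim\sigma_\nu$, and $\int m\,d\tau=\int n\,d\tau$ for every invariant measure $\tau$.
\item[$3.$] The automorphism $T_{\nu,n}$ is obtained from $T_{\mu,m}$ by at most two dual actions.
\end{enumerate}
\end{thm*}

Dual actions are defined in Section~\ref{sec-dual}. The integrals may be infinite, and we use the convention $0\cdot\infty=0$.

\subsection{Uniqueness of the Gaussian structure}

Secondly, we identify the systems which have no nonlinear Gaussian coordinates.

\begin{thm*}[uniqueness of the Gaussian structure, Theorem~\ref{thm-unique}]
Let $\mu$ be singular. The following are equivalent:
\begin{enumerate}\itemsep=0pt
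\item[$1.$] The measure $\mu$ is carried by $R$.
\item[$2.$] Every centered Gaussian process of the form $(y\circ T_{\mu,m}^k)_{k\in\mathbb Z}$ lies in the first chaos.
\item[$3.$] If $T_{\nu,n}\cong T_{\mu,m}$, then $\nu\sim\mu$ and $n=m$ almost everywhere.
\end{enumerate}
\end{thm*}

These conditions hold whenever $T_{\mu,m}$ is mixing, see Corollary~\ref{cor-mixing}. Hence a mixing Gaussian automorphism of zero entropy determines its spectral measure and its multiplicity, and its centralizer consists of linear maps. The conditions can fail, see Example~\ref{ex-digits}.

\subsection{Classification for arbitrary continuous spectral measures}

Thirdly, the absolutely continuous part only contributes through its presence. Write $\mu=\mu_{\rm s}+\mu_{\rm ac}$ for the Lebesgue decomposition. We normalize nonzero measures when needed, and the zero measure gives the one-point system.

\begin{thm*}[classification in the general case, Theorem~\ref{thm-general}]
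We have $T_{\mu,m}\cong T_{\nu,n}$ if and only if $T_{\mu_{\rm s},m}\cong T_{\nu_{\rm s},n}$ and the measures $\mu_{\rm ac}$, $\nu_{\rm ac}$ are both zero or both nonzero.
\end{thm*}

We do not treat non-ergodic systems or actions of other groups.

\section{Preliminaries}

Probability spaces are standard, and inner products are linear in the second variable. We write $\check\rho$ for the reflection of a measure or a function $\rho$ on $\T$.

\subsection{Gaussian spaces and words}\label{sec-words}

We recall some facts from \cite[Chapter~14]{CFS} and~\cite{Janson}. Let $T$ be an automorphism of $(X,\B,\mathbb P)$, with Koopman operator $U$.

\begin{Definition}
A \emph{Gaussian space} is a closed subspace $H\subseteq L^2(X)$ with $UH=H$, which is stable under complex conjugation and whose real elements are centered Gaussian. The automorphism $T$ is \emph{Gaussian} if some Gaussian space generates $\B$.
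\end{Definition}

Let $H$ be generating. The spectral type $\mu$ and the multiplicity $m$ of $U|_H$ determine $T=T_{\mu,m}$. It is ergodic if and only if $\mu$ is continuous, which we always assume. It is mixing if and only if $\widehat\mu(k)\to0$ as $|k|\to\infty$. For a Borel set $D\subseteq\T$, we denote by $H_D$ the spectral subspace of $H$.

The chaos decomposition identifies $L^2(X)$ with the direct sum of the symmetric subspaces of $H^{\otimes n}$, $n\ge0$, where $U$ acts as $U^{\otimes n}$. Let $y_n$ be the $n$-th component of $y\in L^2(X)$. Its joint spectral measure for the $n$ copies of $U$ is a measure $\pi_{y,n}\ll\mu^{\otimes n}$ on $\T^n$. We call the points $(x_1,\dots,x_n)$ \emph{words}, their coordinates \emph{letters}, and $z=x_1+\dots+x_n$ the \emph{total}. The spectral measure of $y$ is the sum over $n$ of the images of $\pi_{y,n}$ under the total.

Let $D,D'$ be disjoint symmetric sets and let $\B_D$ be generated by $H_D$. Then $L^2(\B_D)$ consists of the vectors whose words have all letters in $D$. The space $H_{D'}$ is independent of $\B_D$. Multiplication is an isometry from $H_{D'}\otimes L^2(\B_D)$ onto the space of vectors whose words have one letter in $D'$ and all other letters in $D$.

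From now on we fix $\sigma$ as in~\eqref{eq-sigma}. It is symmetric, its only atom is $0$, and $\sigma*\sigma\sim\sigma$. Unless stated otherwise, ``almost every'' refers to $\sigma$ and its tensor powers.

\begin{Definition}
A \emph{multiplicity function} is a Borel map $s\colon\T\to\{0,1,\dots,\infty\}$ with $s(0)=0$. If $s$ is symmetric, then $T_s$ is the Gaussian automorphism with spectral type $\sigma|_{\{s\ge1\}}$ and multiplicity $s$.
\end{Definition}

Note that $T_{s+s'}\cong T_s\times T_{s'}$, and that the maximal spectral type of $T_s$ is absolutely continuous with respect to $\sigma$.

\subsection{Nonsingular translations}

Let $J(\cdot,g)$ be the density of the absolutely continuous part of $\sigma*\delta_{-g}$ with respect to $\sigma$. By martingale convergence along dyadic partitions, we may take $J$ finite and jointly Borel. We put
\[
A_g=\{x\mid J(x,g)>0\},\qquad \A=\{(x,g)\mid J(x,g)>0\},
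\]
and we say that $x$ \emph{absorbs} $g$ if $(x,g)\in\A$. The translate by $g$ of $\sigma|_{\T\setminus A_g}$ is singular to $\sigma$, whereas
\begin{equation}\label{eq-change}
\int\phi(x+g)J(x,g)\,d\sigma(x)=\int_{A_{-g}}\phi\,d\sigma
\end{equation}
for Borel $\phi\ge0$. For almost every $x\in A_g$ we have $J(x,g)J(x+g,-g)=1$.

A tuple of $\T$-valued functions on a finite measure space is called \emph{regular} if its law is absolutely continuous with respect to a tensor power of $\sigma$. We will use two rules. The first follows from $\sigma*\sigma\sim\sigma=\check\sigma$, and the second from Fubini's theorem.
\begin{itemize}\itemsep=0pt
\item[(R1)] A regular tuple stays regular if we drop an entry, change a sign, or replace two entries by their sum.
\item[(R2)] Let $(x,g,w)$ be regular, where $w$ is a possibly empty tuple. Then $(x+g,g,w)$ is regular if and only if $x$ absorbs $g$ almost everywhere.
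\end{itemize}
The letters of a word are regular under $\pi_{y,n}$ whenever $\mu\ll\sigma$.

\begin{Lemma}\label{lem-cocycle}
For almost every $(x,g,g')$ such that $x$ absorbs $g+g'$, the point $x$ absorbs $g$, the point $x+g$ absorbs $g'$, and $J(x,g+g')=J(x,g)J(x+g,g')$.
\end{Lemma}
\begin{proof}
Restrict $\sigma^{\otimes3}$ to these triples. Fixing $(g,g')$, we see that $(x+g+g',g,g')$ is regular. By (R1), so is $(x+g,g)$. By (R2), $x$ absorbs $g$ and $(x+g,g,g')$ is regular. Applying (R2) once more, $x+g$ absorbs $g'$. The formula is the chain rule for Radon--Nikodym derivatives.
\end{proof}

\begin{Lemma}\label{lem-weil}
Let $\theta$ be a continuous probability measure on $\T$ such that $\theta*\delta_g\ll\sigma$ for $\theta$-almost every $g$. Then $\theta$ is not singular to $\lambda$.
\end{Lemma}
\begin{proof}
Write $\theta*\delta_g=p(\cdot,g)\sigma$ with $p$ jointly Borel. Since $\theta*\theta$ has density $\int p(\cdot,g)\,d\theta(g)$, we have $\theta*\delta_g\ll\theta*\theta$ for $\theta$-almost every $g$. Put $\theta_1=\theta*\check\theta$ and $\theta_\infty=\sum_{k\ge1}2^{-k}\theta_1^{*k}$. For $\theta\otimes\theta$-almost every $(g,g')$ we get $\theta_1*\delta_{\pm(g-g')}\ll\theta_1*\theta_1$. Hence the Borel subgroup $Q=\{t\mid\theta_\infty*\delta_t\sim\theta_\infty\}$ carries $\theta_1$, and therefore $\theta_\infty$.

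By Mackey's theorem \cite[Theorem~7.1]{Mackey}, a standard Borel group with a quasi-invariant probability measure has a second countable locally compact group topology generating its Borel structure. For this topology, the inclusion $Q\to\T$ is Borel, hence continuous. The abelian group $Q$ has an open subgroup $\mathbb R^k\times C$ with $C$ compact. Injectivity forces $k=0$, and $C$ is either finite or all of $\T$. If $C$ were finite, then $Q$ would be countable, although it carries a continuous measure. So $Q=\T$, whence $\theta_\infty\sim\lambda$ and $\theta_1\ll\lambda$.

Finally, $\int\big(\int\sqrt{p(x,g)}\,d\theta(g)\big)^2d\sigma(x)>0$. Expanding the square shows that $\theta*\delta_t\not\perp\theta$ for a set of $t=g-g'$ of positive $\theta_1$-measure, hence of positive Lebesgue measure. If $\theta$ were carried by a Lebesgue null set $N$, we would have $\int\theta(N-t)\,d\lambda(t)=0$, and so $\theta*\delta_t\perp\theta$ for $\lambda$-almost every $t$.
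\end{proof}

\subsection{Ideals and heights}

\begin{Definition}
A Borel set $I\subseteq\T$ is an \emph{ideal} if $1_I(x+g)\ge1_I(x)$ for almost every $(x,g)$.
\end{Definition}

If $I$ is an ideal, then so is $-I$. The set $I_{\rm ac}$ on which $\sigma$ is absolutely continuous with respect to $\lambda$ is a symmetric ideal.

\begin{Lemma}\label{lem-canonical}
Let $H$ and $K$ be two generating Gaussian spaces of an automorphism with maximal spectral type $\sigma$. If $D$ is the complement of a symmetric ideal, then $H_D$ and $K_D$ generate the same $\sigma$-algebra $\B_D$.
\end{Lemma}
\begin{proof}
Expand $y\in K_D$ in the chaos of $H$. Almost every word with a letter in the ideal has its total in the ideal. As the spectral measure of $y$ is carried by $D$, all letters lie in $D$. So $y$ is measurable with respect to $H_D$. The converse follows by symmetry.
\end{proof}

Choose a sequence $(I_j)_{j\ge1}$ of ideals whose indicator functions are $L^1(\sigma)$-dense among those of all ideals. We define the \emph{height} by
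\[
h=\sum_{j\ge1}3^{-j}\big(1_{I_j}+1_{-I_j}\big).
\]
It is symmetric, and $h(x+g)\ge h(x)$ almost everywhere. In particular, every set $\{h>q\}$ is a symmetric ideal.

\begin{Proposition}\label{prop-height}
For almost every $(x,g)\in\A$ with $x\ne0$ and $x\notin I_{\rm ac}$, we have
\[
h(g)<h(x)=h(x+g).
\]
\end{Proposition}
\begin{proof}
Put $\iota(x)=(1_{I_j}(x))_{j\ge1}$. Every summand of $h$ is monotone, so almost everywhere $h(x+g)=h(x)$ implies $\iota(x+g)=\iota(x)$. On $\A$, the pair $(x+g,-g)$ is regular. Hence $h(x)\le h(x+g)\le h(x)$ and $\iota(x+g)=\iota(x)$. Moreover $h(g)\le h(x+g)$, with equality only if $\iota(g)=\iota(x)$.

Assume that equality holds on a set of positive measure. By Fubini's theorem, there is a level set $G$ of $\iota$ such that $\A$ contains a non-null set of pairs $(x,g)\in G\times G$ with $x\notin I_{\rm ac}\cup\{0\}$. By density of the $I_j$, every ideal either contains $G$ or misses $G$, up to a null set. By Lemma~\ref{lem-cocycle}, the set of points not absorbed by $x$ is an ideal, for almost every $x$. So the set $G_1$ of those $x\in G\setminus(I_{\rm ac}\cup\{0\})$ which absorb almost every point of $G$ has positive measure. The normalization $\theta$ of $\sigma|_{G_1}$ is continuous and singular, and $\theta*\delta_g\ll\sigma$ for $\theta$-almost every $g$. This contradicts Lemma~\ref{lem-weil}.
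\end{proof}

\subsection{Invariant measures}

Let $\tau=f\sigma$ with $f\colon\T\to[0,\infty]$. By~\eqref{eq-change}, translation by $g$ carries $\tau|_{A_g}$ to $\tau|_{A_{-g}}$ if and only if
\begin{equation}\label{eq-inv}
f(x+g)J(x,g)=f(x)\qquad\text{for almost every }x\in A_g .
\end{equation}
We then call $\tau$ \emph{$g$-invariant}. So $\tau$ is invariant if it is $g$-invariant for almost every $g$, and in this case $\check\tau$ is invariant too. For a multiplicity function $s$, we denote by $[s]$ the map $\tau\mapsto\int s\,d\tau$ on the set of invariant measures.

The rigid set $R$ is symmetric and contains $0$. For almost every $(x,g)\in\A$ with $g\ne0$, both $x$ and $x+g$ lie outside $R$. Hence $\sigma|_E$ is invariant for every $E\subseteq R$, and $\tau|_{\T\setminus R}$ is invariant whenever $\tau$ is.

The map $\Theta(g)=(g,J(\cdot,g))$ from $\T$ to the separable metric space $\T\times L^1(\sigma)$ is Borel. Let $(E_j)$ be the preimages under $\Theta$ of a countable base. Given a measure $\beta\ll\sigma$, we call $g$ \emph{$\beta$-essential} if $\beta(E_j)>0$ whenever $g\in E_j$. Clearly, $\beta$-almost every $g$ is $\beta$-essential.

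\begin{Lemma}\label{lem-essential}
If $\tau$ is $g$-invariant for $\beta$-almost every $g$, then it is $g$-invariant for every $\beta$-essential $g$.
\end{Lemma}
\begin{proof}
Let $g$ be $\beta$-essential. There are $g_k$ such that $\Theta(g_k)\to\Theta(g)$ and $\tau$ is $g_k$-invariant. The maps $\phi\mapsto\phi(\cdot+g_k)J(\cdot,g_k)$ are contractions of $L^1(\sigma)$ by~\eqref{eq-change}. They converge to the corresponding map for $g$ on continuous functions, hence on all of $L^1(\sigma)$. Apply this to $\phi=1$ and $\phi=\arctan f$. Along a subsequence, $J(x,g_k)\to J(x,g)>0$ and $f(x+g_k)\to f(x+g)$ for almost every $x\in A_g$. So~\eqref{eq-inv} passes to the limit.
\end{proof}

\begin{Definition}
A symmetric multiplicity function $s$ is \emph{thick} if every $\tau$ which is $g$-invariant for almost every $g\in\{s\ge1\}$ is invariant.
\end{Definition}

\begin{Lemma}\label{lem-thick}
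Let $\sigma\sim\sigma_\mu$, and let $s$ be a symmetric multiplicity function such that $\{s\ge1\}\cap E_j$ has positive $\mu$-measure whenever $E_j$ has. Then $s$ is thick.
\end{Lemma}
\begin{proof}
Let $\tau$ be $g$-invariant for almost every $g\in\{s\ge1\}$. Every $\mu$-essential point is essential for $\mu|_{\{s\ge1\}}$. So $\tau$ is $g$-invariant for $\mu$-almost every $g$, by Lemma~\ref{lem-essential}. If the same holds for $\mu^{*k}$, then Lemma~\ref{lem-cocycle} gives
\[
f(x+g+g')J(x,g+g')=f(x+g)J(x,g)=f(x)
\]
for $\mu^{*k}\otimes\mu$-almost every $(g,g')$ and almost every $x\in A_{g+g'}$. We conclude by induction on $k$.
\end{proof}

Outside the rigid set, multiplicity functions can be halved.

\begin{Lemma}\label{lem-half}
Let $s$ be a symmetric multiplicity function vanishing on $R$, and let $(F_j)$ be countably many non-null subsets of $\{s\ge1\}$. There are Borel sets $B,B'$ such that
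\begin{itemize}\itemsep=0pt
\item the sets $B$, $B'$, $-B$, $-B'$ partition $\{s\ge1\}$ up to a null set,
\item we have $[s1_B]=[s1_{B'}]$ and $[s1_{-B}]=[s1_{-B'}]$,
\item both $B\cup-B$ and $B'\cup-B'$ meet every $F_j$ in a non-null set.
\end{itemize}
\end{Lemma}
\begin{proof}
Treating the level sets of $s$ separately, we may assume that $s=1_L$. Call two non-null sets $B,B'$ \emph{matched} if $B,B',-B,-B'$ are disjoint and $\tau(B)=\tau(B')$ for all invariant $\tau$. Using $\check\tau$, we then also have $\tau(-B)=\tau(-B')$.

We claim that every non-null set $F\subseteq L$ contains two matched sets. Since $F$ misses $R$, there are uncountably many $\sigma$-essential $g$ for which $F\cap A_g$ is non-null. For these $g$, the sets $W_g=((F\cap A_g)+g)\cap A_{-g}$ are non-null. So $W=W_g\cap W_{g'}$ is non-null for some $g\ne g'$, and $\sigma|_W$ is continuous. After intersecting $W$ with a suitable short arc, the four sets $\pm(W-g)$ and $\pm(W-g')$ are disjoint. By Lemma~\ref{lem-essential}, every invariant $\tau$ satisfies $\tau(W-g)=\tau(W)=\tau(W-g')$. This proves the claim.

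Choose non-null sets $F_j'\subseteq F_j$ with $\sigma(F'_{j+1})<\sigma(F'_j)/5$, and remove $\bigcup_{i>j}(F_i'\cup-F_i')$ from $F'_j$. The resulting sets are non-null, and their symmetrizations are disjoint. Take two matched sets in each of them, and extend to a maximal family of matched pairs with disjoint symmetrizations. This family is countable, and by the claim it exhausts $L$. Let $B$ and $B'$ be the unions of its first and second members.
\end{proof}

\section{Dual actions on Gaussian automorphisms}\label{sec-dual}

We now construct isomorphisms. We first let a stationary unitary matrix act on a circular family, and then decide when such a matrix exists. Singularity plays no role in this section.

\subsection{Invariance of circular families}

Let $\mathcal H=L^2(\sigma)\otimes\ell^2$, and let $U$ act on it as multiplication by $e^{2\pi ix}$. For a multiplicity function $e$, let $p_e$ be the projection whose fiber over $x$ projects onto the first $e(x)$ coordinates of $\ell^2$.

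Let $S$ be an ergodic automorphism of a probability space $Y$, with maximal spectral type absolutely continuous with respect to $\sigma$. We also write $S$ for its Koopman operator. The algebra of \emph{stationary matrices} is
\[
\N_Y=\big\{u\in B(\mathcal H)\mathbin{\overline\otimes}L^\infty(Y)\mid u(\omega)U=Uu(S\omega)\text{ almost surely}\big\}.
\]
It is the commutant of $U\otimes S$ and $1\otimes L^\infty(Y)$, and it contains every $p_e$.

\begin{Proposition}\label{prop-dual}
If $p_e$ and $p_{e'}$ are Murray--von Neumann equivalent in $\N_Y$, then
\[
S\times T_{e+\check e}\cong S\times T_{e'+\check e'} .
\]
\end{Proposition}
\begin{proof}
The system $T_{e+\check e}$ is generated by a circular complex Gaussian family $c(\xi)$, $\xi\in p_e\mathcal H$. This means that $c$ is a linear isometry onto jointly Gaussian centered variables, with $\E[c(\xi)c(\eta)]=0$ and $c(\xi)\circ T_{e+\check e}=c(U\xi)$. Let $u\in\N_Y$ satisfy $u^*u=p_e$ and $uu^*=p_{e'}$. On the product space, define
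\[
c'(\xi')=c\big(u(\omega)^*\xi'\big),\qquad \xi'\in p_{e'}\mathcal H,\quad \omega\in Y .
\]
In orthonormal bases, this reads $c'_i=\sum_jv_{ij}c_j$, where $(v_{ij})$ is a unitary matrix with entries in $L^\infty(Y)$. For almost every fixed $\omega$, the family $c'$ is circular. Hence $c'$ is circular and independent of $\omega$. Since $c_j=\sum_i\overline{v_{ij}}\,c'_i$, it generates the product $\sigma$-algebra together with $\omega$. Finally, $Uu(S\omega)^*=u(\omega)^*U$ gives $c'(\xi')\circ(S\times T_{e+\check e})=c'(U\xi')$.
\end{proof}

\begin{Definition}
If $S$ is Gaussian, we call the passage from $S\times T_{e+\check e}$ to $S\times T_{e'+\check e'}$ in Proposition~\ref{prop-dual} a \emph{dual action}.
\end{Definition}

\subsection{Traces on stationary matrices}

Integrating out the coefficients defines a conditional expectation $\E$ from $\N_Y$ onto $\{U\}'=L^\infty(\sigma;B(\ell^2))$. For $\tau=f\sigma$, we obtain a normal weight
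\[
\Tr_\tau(a)=\int\Tr\big(\E(a)(x)\big)\,d\tau(x),\qquad a\in\N_Y,\quad a\ge0,
\]
with $\Tr_\tau(p_e)=\int e\,d\tau$. Let $\N^1_Y$ be the corner of $\N_Y$ given by the first coordinate of $\ell^2$. It acts on $L^2(\sigma)\otimes L^2(Y)$.

Decomposing into cyclic subspaces generated by real vectors, we write $L^2(Y)=\bigoplus_kL^2(\sigma|_{Z_k})$ with symmetric sets $Z_k$. Here $S$ acts as multiplication by $e^{2\pi ig}$, and complex conjugation acts as $b\mapsto\overline{b(-\,\cdot\,)}$. A vector of $L^2(\sigma)\otimes L^2(Y)$ is thus an $\ell^2$-valued function of $(x,g)$.

\begin{Lemma}\label{lem-trace}
If $\tau$ is invariant, then $\Tr_\tau(u^*u)=\Tr_\tau(uu^*)$ for all $u\in\N_Y$.
\end{Lemma}
\begin{proof}
Summing over the matrix entries with respect to $\ell^2$, we may assume that $u\in\N_Y^1$. Put $\zeta=u(1\otimes1)$ and $\zeta'=u^*(1\otimes1)$. As $u$ commutes with $U\otimes S$, we have
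\begin{equation}\label{eq-kernel}
u(\xi\otimes1)=\xi(x+g)\zeta(x,g),\qquad u^*(\xi\otimes1)=\xi(x+g)\zeta'(x,g)
\end{equation}
for $\xi\in L^\infty(\sigma)$. The identity $\langle u(\xi\otimes1),\eta\otimes b\rangle=\langle\xi\otimes\bar b,u^*(\eta\otimes1)\rangle$ holds for bounded $b$, and by continuity for all $b\in L^2(Y)$. In the $k$-th component it reads
\[
\iint\overline{\xi(x+g)\zeta_k(x,g)}\,\eta(x)b(g)\,d\sigma(x)d\sigma(g)=\iint\overline{\xi(x)}\,\zeta'_k(x,-g)\,\eta(x-g)b(g)\,d\sigma(x)d\sigma(g).
\]
By (R2) and~\eqref{eq-change}, this identity is equivalent to the statement that $\zeta$ and $\zeta'$ vanish off $\A$ and
\begin{equation}\label{eq-adjoint}
\overline{\zeta_k(x,g)}=\zeta'_k(x+g,-g)J(x,g)\qquad\text{on }\A .
\end{equation}
Letting $|\xi|^2$ increase to $f$ in~\eqref{eq-kernel}, and then using \eqref{eq-change} and~\eqref{eq-adjoint}, we get
\begin{gather}
\Tr_\tau(u^*u)=\iint_{\A}f(x+g)|\zeta|^2\,d\sigma\,d\sigma,\nonumber\\
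\Tr_\tau(uu^*)=\iint_{\A}f(x+g)|\zeta'|^2\,d\sigma\,d\sigma=\iint_{\A}\frac{f(x)}{J(x,g)}|\zeta|^2\,d\sigma\,d\sigma .\label{eq-two}
\end{gather}
The two expressions agree by~\eqref{eq-inv}.
\end{proof}

If the coefficients come from a thick part of the process, then the invariant measures account for all traces.

\begin{Proposition}\label{prop-compare}
Let $S=T_s$ with $s$ thick. If $[e]=[e']$, then $p_e$ and $p_{e'}$ are equivalent in $\N_Y$.
\end{Proposition}
\begin{proof}
In a von Neumann algebra with separable predual, two projections are equivalent if they have the same value under every normal trace with values in $[0,\infty]$. This follows from the comparison theory in \cite[Chapter~V]{Takesaki}: the semifinite traces compare finite projections, and the traces with values in $\{0,\infty\}$ compare central supports.

Let $t$ be such a trace on $\N_Y$. Its restriction to $L^\infty(\sigma)\subseteq\N^1_Y$ is a measure $\tau=f\sigma$ with $f\colon\T\to[0,\infty]$, and $t(p_e)=\int e\,d\tau$ for all $e$. It suffices to prove that $\tau$ is invariant.

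For positive $a\in\N_Y^1$ we have $U^{-k}a(\omega)U^k=a(S^k\omega)$. By the ergodic theorem, the averages of these conjugates converge weakly to $\E(a)$. Lower semicontinuity gives $\Tr_\tau(a)\le t(a)$. Equality holds if $a=1_Ea1_E$ with $\tau(E)<\infty$, since $t$ is a normal functional on that corner. Therefore
\begin{equation}\label{eq-ineq}
\Tr_\tau(u^*u)\le\Tr_\tau(uu^*)\qquad\text{whenever } u=1_Eu\in\N_Y^1\text{ and }\tau(E)<\infty .
\end{equation}

We may choose the first cyclic subspace inside the Gaussian space of $S$, with $Z_1=\{s\ge1\}$. Assume that $f(x+g)J(x,g)>f(x)$ on a non-null set $C\subseteq\A\cap(\T\times Z_1)$. Shrinking $C$, we have $f(x)\le c$ and $c^{-1}\le J\le c$ on $C$, for some constant $c$. Put $E=\{f\le c\}$. Let $\zeta_1=1_C$ and $\zeta_k=0$ for $k>1$, and define $\zeta'$ by~\eqref{eq-adjoint}. Both $\zeta$ and $\zeta'$ are bounded. On the algebraic tensor product of $L^\infty(\sigma)$ and $L^\infty(Y)$, set
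\[
u_0(\xi\otimes b)=(1\otimes b)\big[\xi(x+g)\zeta\big],\qquad u'_0(\xi\otimes b)=(1\otimes b)\big[\xi(x+g)\zeta'\big].
\]
By the computation leading to~\eqref{eq-adjoint}, these operators are formal adjoints. They commute with $U\otimes S$ and with $1\otimes L^\infty(Y)$. So the closure $u$ of $u_0$ is affiliated with $\N_Y^1$, and $u=1_Eu$.

The truncations $u_l=u1_{[0,l]}(|u|)$ lie in $\N^1_Y$. They satisfy $\|u_l(\xi\otimes1)\|\uparrow\|u(\xi\otimes1)\|$ and $\|u_l^*(\xi\otimes1)\|\le\|u^*(\xi\otimes1)\|$. Apply~\eqref{eq-ineq} to $u_l$ and let $l\to\infty$. As in~\eqref{eq-two}, we obtain
\[
\iint_Cf(x+g)\,d\sigma\,d\sigma\le\iint_C\frac{f(x)}{J(x,g)}\,d\sigma\,d\sigma<\infty,
\]
which contradicts the choice of $C$. Thus $f(x+g)J(x,g)\le f(x)$ on $A_g$, for almost every $g\in Z_1$. The same inequality for $-g$ gives the reverse one. Since $s$ is thick, $\tau$ is invariant.
\end{proof}

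\begin{Corollary}\label{cor-move}
Let $s,b,b'$ be symmetric multiplicity functions. Assume that $s$ is thick, that $b$ and $b'$ vanish on $R$, and that $[b]=[b']$. Then $T_{s+b'}$ is obtained from $T_{s+b}$ by a dual action.
\end{Corollary}
\begin{proof}
Apply Lemma~\ref{lem-half} to $b$ and put $e=b1_{B\cup-B'}$. Then $b=e+\check e$ and $[e]=[b1_{B\cup-B}]=\frac12[b]$. Similarly, $b'=e'+\check e'$ with $[e']=\frac12[b']$. Now use Propositions~\ref{prop-compare} and~\ref{prop-dual}.
\end{proof}

\section{Gaussian processes inside a Gaussian automorphism}

We turn to the obstruction. Throughout this section, $H$ is a generating Gaussian space of $T=T_{\mu,m}$ and $\sigma\sim\sigma_\mu$. Furthermore, $K\subseteq L^2(X)$ is any other Gaussian space. We do not assume that $H$ and $K$ are jointly Gaussian.

\subsection{A technical lemma on information}

The following estimate is a form of Shannon's bound for the Gaussian channel. We write $P_V$ for the orthogonal projection onto a subspace $V$.

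\begin{Lemma}\label{lem-info}
Let $V\subseteq H$ be finite-dimensional and let $n\ge1$. For every orthonormal family $(y^j)$ in $K$, we have
\[
\sum_j\big\|P_V^{\otimes n}y^j_n\big\|^2\le2^{n+1}\dim V .
\]
\end{Lemma}
\begin{proof}
We may assume that the family is finite. The left-hand side is a squared Hilbert--Schmidt norm, which increases if we enlarge $V$ or the span of the family. After adding complex conjugates, we may therefore assume that $y=(y^j)$ is a real standard Gaussian vector. We may also assume that $V$ is spanned by the coordinates of a real standard Gaussian vector $x$, whose dimension $d$ is at most twice the original $\dim V$.

On an extension of $X$, let $x'$ be a copy of $x$ independent of $\B$. Put $w=(x+x')/\sqrt2$ and $a(w)=\E[y\,|\,w]$. The vectors $y$ and $w$ are conditionally independent given $x$. By Mehler's formula, conditioning on $w$ multiplies the Hermite polynomials of degree $n$ in $x$ by $2^{-n/2}$. Hence the sum in question is at most $2^n\E|a(w)|^2$.

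Let $p(w)$ be the density of $w$, and $p(w|x)$ its conditional density. Since $y$ is standard Gaussian,
\[
\E\left[e^{\langle a(w),y\rangle-|a(w)|^2/2}\,\frac{p(w)}{p(w|x)}\right]=\int p(v)\,\E\Big[e^{\langle a(v),y\rangle-|a(v)|^2/2}\Big]\,dv=1 .
\]
Jensen's inequality and $\E\langle a(w),y\rangle=\E|a(w)|^2$ give
\[
\tfrac12\E|a(w)|^2\le\E\log\frac{p(w|x)}{p(w)}=\frac d2\log2 .
\]
So the sum is at most $2^nd$.
\end{proof}

\subsection{Existence of dominant letters}

\begin{Definition}
A letter $x_p$ of a word with total $z$ is \emph{dominant} if $x_p$ absorbs $z-x_p$.
\end{Definition}

\begin{Theorem}\label{thm-dominant}
Let $y\in K$ and $n\ge1$. Then $\pi_{y,n}$-almost every word has a dominant letter.
\end{Theorem}
\begin{proof}
Let $\rho\ll\sigma$ be the spectral measure of $y$, and let $B\subseteq\T^n$ be the set of words without a dominant letter. Write $H=\bigoplus_{i\ge1}L^2(\sigma|_{\{m\ge i\}})$. Fix $M\ge1$, and let $H^M$ be the sum of the first $M$ summands. Fix also $L>1$.

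\emph{Discretization.} Let $N\ge2$ be a power of $2$. Divide $\T$ into $2nN$ half-open \emph{cells} of equal length, starting at $0$, and let $c(x)$ be the cell of $x$. For a cell $c$, let $V_c\subseteq H^M$ be spanned by the indicator functions of $c$ in the $M$ summands. For a box $C=c_1\times\dots\times c_n$, put $P_C=P_{V_{c_1}}\otimes\dots\otimes P_{V_{c_n}}$. These projections are mutually orthogonal. By martingale convergence,
\begin{equation}\label{eq-mart}
\sum_CP_Cy_n\longrightarrow y':=P_{H^M}^{\otimes n}y_n\qquad\text{as }N\to\infty .
\end{equation}
Consider the arcs $\big[\frac l{2N},\frac{l+2}{2N}\big)$ for $l\in\mathbb Z/2N\mathbb Z$. According to the parity of $l$, they form two partitions of $\T$. The totals of the words in a box $C$ all lie in one such arc, which we choose and call $I(C)$. We say that $C$ is \emph{heavy} if $\sigma(c_p)\ge L\rho(I(C))$ for all $p$.

\emph{Heavy boxes carry little of $y$.} For $r\in\mathbb Z$, let $\mathcal I_r$ be the set of our arcs $I$ with $2^{-r}\le\rho(I)<2^{1-r}$. Let $W_r$ be the sum of the spaces $V_c$ with $\sigma(c)\ge L2^{-r}$. Put $y^I=1_I(U)y\in K$, where $1_I(U)$ is the spectral projection.

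We always have $P_Cy_n=P_Cy^{I(C)}_n$, which vanishes if $\rho(I(C))=0$. If $C$ is heavy and $I(C)\in\mathcal I_r$, then $P_C\le P_{W_r}^{\otimes n}$. The vectors $\rho(I)^{-1/2}y^I$, $I\in\mathcal I_r$, form two orthonormal families. So Lemma~\ref{lem-info} yields
\begin{align}
\sum_{C\text{ heavy}}\|P_Cy_n\|^2&\le\sum_r\sum_{I\in\mathcal I_r}\big\|P_{W_r}^{\otimes n}y^I_n\big\|^2\le2^{n+3}\sum_r2^{-r}\dim W_r\nonumber\\
&\le2^{n+3}M\sum_c\ \sum_{r\colon2^{-r}\le\sigma(c)/L}2^{-r}\le\frac{2^{n+4}M}L .\label{eq-heavy}
\end{align}

\emph{Most words of $B$ lie in heavy boxes.} Let $O_N$ be the union of the heavy boxes. We claim that $\pi_{y,n}(B\setminus O_N)\to0$. For a word in $C$ with total $z$, the arc $I(C)$ is contained in $[z-\frac1N,z+\frac1N]$. Each pair $(x_p,z-x_p)$ is regular, and on $B$ it lies outside $\A$. It is therefore enough to show, for every fixed $g$, that
\begin{equation}\label{eq-ratio}
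\frac{\rho'\big([x-\frac1N,x+\frac1N]\big)}{\sigma(c(x))}\longrightarrow0\qquad\text{in $\sigma$-measure on }\T\setminus A_g,
\end{equation}
where $\rho'=\rho*\delta_{-g}$. The measure $\rho'$ is singular to $\sigma|_{\T\setminus A_g}$. Given $\varepsilon>0$, choose a compact set $F$ with $\sigma(F\setminus A_g)=0$ and $\rho'(\T\setminus F)<\varepsilon$. For $x\notin F$, the part $\rho'|_F$ contributes nothing to~\eqref{eq-ratio} once $N$ is large. The contribution of the remaining part has $\sigma$-integral at most
\[
\sum_c\rho'\big((c+[-\tfrac1N,\tfrac1N])\setminus F\big)\le(4n+2)\varepsilon .
\]
This proves \eqref{eq-ratio}, and hence the claim.

\emph{Conclusion.} The claim gives $\|1_{B\setminus O_N}y'\|\to0$. By \eqref{eq-mart} and~\eqref{eq-heavy}, we have $\limsup_N\|1_{O_N}y'\|^2\le2^{n+4}M/L$. Letting $L\to\infty$, we get $1_By'=0$. Letting $M\to\infty$, we get $\pi_{y,n}(B)=0$.
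\end{proof}

\section{Isomorphism theorems}

We can now prove the results of Section~\ref{sec-main}.

\subsection{The singular case}

\begin{Theorem}\label{thm-singular}
Let $\mu$ and $\nu$ be continuous, symmetric and singular. The following are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$1.$] The automorphisms $T_{\mu,m}$ and $T_{\nu,n}$ are isomorphic.
\item[$2.$] We have $\sigma_\mu\sim\sigma_\nu$, and $\int m\,d\tau=\int n\,d\tau$ for every invariant measure $\tau$.
\item[$3.$] The automorphism $T_{\nu,n}$ is obtained from $T_{\mu,m}$ by at most two dual actions.
\end{enumerate}
\end{Theorem}
\begin{proof}
Implication $(1)\rightarrow(2)$: We may assume that a single system $(X,T)$ has two generating Gaussian spaces $H$ and $K$, with data $(\mu,m)$ and $(\nu,n)$. Both $\sigma_\mu$ and $\sigma_\nu$ represent its maximal spectral type $\sigma$. As unitary representations, we identify $H$ with $p_m\mathcal H$ and $K$ with $p_n\mathcal H$.

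Expand $y\in K$ in the chaos of $H$. By Theorem~\ref{thm-dominant}, almost every word has a dominant letter $x_p$. As $\mu$ is continuous and singular, Proposition~\ref{prop-height} gives
\begin{equation}\label{eq-top}
h(z)=h(x_p)>h(z-x_p)\ge h(x_i)\qquad\text{for all }i\ne p .
\end{equation}

Fix $k\ge1$. For $q\in2^{-k}\mathbb Z$, let $H_q$ and $K_q$ be the spectral subspaces for $\{q<h\le q+2^{-k}\}$. By Lemma~\ref{lem-canonical}, the spectral subspaces of $H$ and of $K$ for $\{h\le q\}$ generate the same $\sigma$-algebra $\B_q$. Multiplication defines isometries
\[
j_H\colon H_q\otimes L^2(\B_q)\to L^2(X),\qquad j_K\colon K_q\otimes L^2(\B_q)\to L^2(X).
\]
They intertwine the Koopman operators and commute with $L^\infty(\B_q)$. Hence $j_H^*j_K$ is given by a stationary $\B_q$-measurable field of contractions from $K_q$ to $H_q$. The direct sum of these fields over $q$ is a contraction $u_k\in p_m\N_Xp_n$.

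By Section~\ref{sec-words}, $\|u_k(y\otimes1)\|^2$ is the total mass of the words of $y$ with the following property: for the $q$ with $q<h(z)\le q+2^{-k}$, one letter has height in $(q,q+2^{-k}]$ and all other letters have height at most $q$. By~\eqref{eq-top}, almost every word has this property for all large $k$. So $\|u_k(y\otimes1)\|\to\|y\|$ for all $y\in K$, which means that $\E(u_k^*u_k)\to p_n$ weakly.

Let $\tau$ be invariant. Lower semicontinuity and Lemma~\ref{lem-trace} give
\[
\int n\,d\tau\le\liminf_k\Tr_\tau(u_k^*u_k)=\liminf_k\Tr_\tau(u_ku_k^*)\le\Tr_\tau(p_m)=\int m\,d\tau .
\]
The reverse inequality follows by exchanging $H$ and $K$.

Implication $(2)\rightarrow(3)$: Testing against the invariant measures $\sigma|_E$ for $E\subseteq R$, we get $m=n$ almost everywhere on $R$. Put $r=m1_R=n1_R$. Restricting invariant measures to $\T\setminus R$, we also get $[m1_{\T\setminus R}]=[n1_{\T\setminus R}]$.

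Apply Lemma~\ref{lem-half} to $m1_{\T\setminus R}$ and to those sets $(E_j\cap\{m\ge1\})\setminus R$ which are non-null. With $a=m1_{B\cup-B}$ and $b=m1_{B'\cup-B'}$, we obtain
\begin{equation}\label{eq-split}
m=r+a+b,\qquad [a]=[b]=\tfrac12[m1_{\T\setminus R}] .
\end{equation}
By Lemma~\ref{lem-thick}, both $r+a$ and $r+b$ are thick. In the same way $n=r+a'+b'$, where $r+b'$ is thick and $[a']=[b']=\frac12[n1_{\T\setminus R}]$. Thus $[a]=[a']$ and $[b]=[b']$. Corollary~\ref{cor-move} now gives two dual actions
\[
T_m=T_{r+a+b}\longrightarrow T_{r+a+b'}\longrightarrow T_{r+a'+b'}=T_n ,
\]
the first with coefficients in $T_{r+a}$ and the second with coefficients in $T_{r+b'}$.

Implication $(3)\rightarrow(1)$: This is Proposition~\ref{prop-dual}.
\end{proof}

\subsection{The rigid case and the mixing case}

\begin{Theorem}\label{thm-unique}
Let $\mu$ be continuous, symmetric and singular, and let $H$ be the defining Gaussian space of $T_{\mu,m}$. The following are equivalent:
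\begin{enumerate}\itemsep=0pt
\item[$1.$] The measure $\mu$ is carried by $R$.
\item[$2.$] Every Gaussian space of $T_{\mu,m}$ is contained in $H$.
\item[$3.$] If $T_{\nu,n}\cong T_{\mu,m}$, then $\nu\sim\mu$ and $n=m$ almost everywhere.
\end{enumerate}
\end{Theorem}
\begin{proof}
Implication $(1)\rightarrow(2)$: In a word of length at least two, we have $z-x_p\ne0$ almost everywhere, since $\mu$ is continuous. As $x_p\in R$, almost no such word has a dominant letter. By Theorem~\ref{thm-dominant}, every vector of a Gaussian space lies in the first chaos.

Implication $(2)\rightarrow(3)$: Let $K\subseteq H$ be a generating Gaussian space. Then $H\ominus K$ is independent of $K$, and therefore zero.

Implication $(3)\rightarrow(1)$: Assume that $\mu$ is not carried by $R$. In~\eqref{eq-split}, the functions $a$ and $b$ are then nonzero and have disjoint supports. Corollary~\ref{cor-move} gives $T_m\cong T_{r+2a}$. The spectral measure of the latter vanishes on $\{b\ge1\}$, so it is not equivalent to $\mu$.
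\end{proof}

\begin{Corollary}\label{cor-mixing}
If $\mu$ is singular and $T_{\mu,m}$ is mixing, then the conditions of Theorem~\ref{thm-unique} hold. In particular, every automorphism commuting with $T_{\mu,m}$ preserves $H$.
\end{Corollary}
\begin{proof}
Put $\sigma_0=\sigma|_{\T\setminus\{0\}}$, so that $\widehat{\sigma_0}(l)\to0$ as $|l|\to\infty$. Let $\theta$ be the singular part of $\sigma_0$. Put $\phi_k=k1_{[0,1/k]}$ and $\xi_k=\sqrt{\theta*\phi_k}$. These functions are bounded in $L^2(\lambda)$ and tend to $0$ Lebesgue almost everywhere, hence weakly. With $\theta_g=\theta\wedge(\theta*\delta_g)$, we have $\xi_k(x)\xi_k(x-g)\ge(\theta_g*\phi_k)(x)$. Integrating in $x$ and $g$ gives
\[
\int\theta_g(\T)\,d\sigma_0(g)\le\sum_{l\in\mathbb Z}\widehat{\sigma_0}(l)\,\big|\widehat{\xi_k}(l)\big|^2\longrightarrow0 .
\]
So $\theta*\delta_g\perp\theta$ for almost every $g\ne0$. On the other hand, $\mu\ll\theta$. The measure $\mu|_{A_g}*\delta_g$ is continuous, singular, and absolutely continuous with respect to $\sigma$, hence with respect to $\theta$. Therefore $\mu(A_g)=0$ for almost every $g\ne0$, and $\mu$ is carried by $R$.
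\end{proof}

\begin{Example}\label{ex-digits}
Here is a singular measure which is not carried by $R$. Let $X_k$ be uniform on the integers in $[-2^k,2^k]$ and let $\varepsilon_k$ be uniform on $\{\pm1\}$, all independent. Let $\theta$ and $\beta$ be the laws of
\[
\sum_{k\ge1}X_k4^{-k^2}\qquad\text{and}\qquad\sum_{k\ge1}\varepsilon_k4^{-k^2}
\]
modulo $1$. Both measures are symmetric, and they are continuous by L\'evy's criterion for infinite convolutions. They are singular, as their supports are covered by $2^{k^2/2+O(k)}$ arcs of length $2^{-2k^2+O(k)}$, for each $k$.

The event that $|X_k|<2^k$ for all $k$ has positive probability. The corresponding part $\theta'$ of $\theta$ satisfies $\theta'*\delta_g\le\theta$ for every $g=\sum_k\varepsilon_k4^{-k^2}$. So $\mu=\frac12(\theta+\beta)$ is not carried by $R$. By Theorem~\ref{thm-unique}, the system $T_\mu$ has zero entropy and yet admits nonlinear Gaussian generators.
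\end{Example}

\subsection{The general case}

We need two known results. Nontrivial factors of Bernoulli shifts are Bernoulli, and any two Bernoulli shifts of infinite entropy are isomorphic~\cite{Ornstein}. Moreover, a Gaussian automorphism whose spectral measure is not singular has infinite entropy \cite{Pinsker,delaRue}.

\begin{Theorem}\label{thm-general}
Let $\mu$ and $\nu$ be continuous and symmetric. The following are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$1.$] The automorphisms $T_{\mu,m}$ and $T_{\nu,n}$ are isomorphic.
\item[$2.$] The measures $\mu_{\rm ac}$ and $\nu_{\rm ac}$ are both zero or both nonzero. Moreover, either $\mu_{\rm s}=\nu_{\rm s}=0$, or both are nonzero and $(\mu_{\rm s},m)$, $(\nu_{\rm s},n)$ satisfy the second condition of Theorem~\ref{thm-singular}.
\end{enumerate}
\end{Theorem}
\begin{proof}
Implication $(1)\rightarrow(2)$: Apply Lemma~\ref{lem-canonical} with $D=\T\setminus I_{\rm ac}$. The factor $\B_D$ is isomorphic both to $T_{\mu_{\rm s},m}$ and to $T_{\nu_{\rm s},n}$, so Theorem~\ref{thm-singular} applies unless this factor is trivial. Furthermore, $\B_D=\B$ holds if and only if $\mu_{\rm ac}=0$, and also if and only if $\nu_{\rm ac}=0$.

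Implication $(2)\rightarrow(1)$: We have $T_{\mu,m}\cong T_{\mu_{\rm s},m}\times T_{\mu_{\rm ac},m}$, and likewise for $\nu$. The singular factors are isomorphic by Theorem~\ref{thm-singular}. If the absolutely continuous factors are nontrivial, then they are factors of the Bernoulli shift $T_{\lambda,\infty}$ and have infinite entropy. Hence they are isomorphic as well.
\end{proof}

Together with Corollary~\ref{cor-mixing}, this gives a simple answer in the mixing case.

\begin{Corollary}
Two mixing Gaussian automorphisms $T_{\mu,m}$ and $T_{\nu,n}$ are isomorphic if and only if $\mu_{\rm s}\sim\nu_{\rm s}$, the multiplicities agree $\mu_{\rm s}$-almost everywhere, and $\mu_{\rm ac}$, $\nu_{\rm ac}$ are both zero or both nonzero.
\end{Corollary}
\begin{proof}
The singular factors are again mixing, so Corollary~\ref{cor-mixing} applies to them.
\end{proof}

\end{document}
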